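\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\pr}{\noindent{\bf Proof:}\quad}
\newcommand{\re}{\noindent{\bf Remark:}\quad}
\newcommand{\QED}{\hfill$\Box$\bigskip}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\G}{\Gamma}
\newcommand{\cN}{{\cal N}}
\newcommand{\bE}{{\bf E}}
\newcommand{\real}{{\rm Re}\,}

\begin{document}

\title{The boundary sine-Gordon model\\ solved in the whole subcritical range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the boundary sine-Gordon model on the circle for every coupling and
every dimension $0<g<1$ of the cosine. When the ultraviolet cutoff is removed,
the partition function in each charge sector and each winding sector converges
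to a spectral determinant of an anharmonic oscillator. This proves the
prediction of Dorey--Tateo and Bazhanov--Lukyanov--Zamolodchikov for this model.
It yields the exact free energy, boundary entropy and dual coupling. For $g<1/2$
we also obtain the law of the imaginary chaos on the circle and the partition
function of the anisotropic Kondo problem.
\end{abstract}

\tableofcontents

\section{Introduction}

Our subject is a free massless field in the unit disc with a cosine interaction
on the boundary. Integrating out the interior leaves the formal partition function
\begin{equation}
Z=\int\exp\Bigl(2z\int\cos\phi(x)\,dx-\frac1g\sum_{k\ge1}k|\hat\phi_k|^2\Bigr)
\prod_x d\phi(x).
\end{equation}
Here $x\in{\bf R}/2\pi{\bf Z}$, and all integrals over the circle use Lebesgue
measure normalized to have mass one. The model describes an impurity in a
Luttinger liquid and a damped quantum particle in a periodic potential. It is
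also a gas of charges $\pm1$ on a ring with logarithmic interaction. The cosine
has dimension $g$ and is relevant for $g<1$.

To define the model, fix a smooth nonincreasing function $\chi$ on $[0,\infty)$
which equals $1$ near the origin and vanishes on $[1,\infty)$. For $0<\ep\le1$ let
$X_\ep$ be the centered Gaussian field with covariance $gG_\ep(x-y)$, where
\begin{equation}
G_\ep(x)=2\sum_{k\ge1}\chi(\ep k)\,\frac{\cos kx}{k}.
\end{equation}
For a constant mode $\theta$ and an integer winding number $m$ put
\begin{equation}\label{Zdef}
Z^\ep(z,\theta,m)=\bE\exp\Bigl(2z\,e^{gG_\ep(0)/2}
\int\cos\bigl(\theta+mx+X_\ep(x)\bigr)dx\Bigr).
\end{equation}
The {\it charge sectors} ($q\ge0$) and {\it winding sectors} ($m\ge1$) are
\begin{equation}
Z^\ep_q(z)=\int e^{-iq\theta}Z^\ep(z,\theta,0)\,d\theta,
\qquad Y^\ep_m(z)=Z^\ep(z,0,m).
\end{equation}
Thus $Z^\ep_0$ is the partition function, and $Z^\ep_q/Z^\ep_0$ is the expectation
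of $e^{iq\theta}$. For $m\ne0$ rotation invariance makes (\ref{Zdef}) independent
of $\theta$.

As $g$ increases from $1/2$ to $1$, more and more Taylor coefficients of
$\log Z_0^\ep$ need renormalization. We set
\begin{equation}
\rho=\frac1{2(1-g)},\qquad N=\lfloor\rho\rfloor,
\end{equation}
and let $P^\ep(z)$ be the Taylor polynomial of $\log Z^\ep_0$ of degree $2N$. It
vanishes when $g<1/2$.

The solution is expressed through the equation
\begin{equation}\label{ode}
\psi''(s)=\Bigl(\frac{p^2}4+e^s+\ka e^{gs}\Bigr)\psi(s),\qquad s\in{\bf R}.
\end{equation}
Let $f$ be the solution with $f\sim e^{ps/2}$ as $s\to-\infty$. Let $\psi$ be the
solution with $\psi\sim e^{-s/4-S(s)}$ as $s\to+\infty$, where
\begin{equation}\label{Sdef}
S(s)=2e^{s/2}+\sum_{k=1}^N\binom{1/2}{k}\ka^k\int_0^se^{(1/2-k(1-g))u}\,du .
\end{equation}
Their Wronskian defines the {\it spectral determinant}
\begin{equation}\label{Ddef}
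D_p(\ka)=\frac{\sqrt\pi}{\G(1+p)}\,(f'\psi-f\psi').
\end{equation}
It is entire in $\ka$ and $D_p(0)=1$. Let $P(\ka)$ be the Taylor polynomial of
$\log D_0$ of degree $N$, and write
\begin{equation}
\cN_q(g)=\frac{\G(1+qg)}{q!\,\G(1+g)^q}.
\end{equation}

We can now state the ultraviolet result.

\begin{theorem}\label{uvthm}
Let $0<g<1$ and put $\ka=z^2/\G(g)^2$. As $\ep\to0$, uniformly for $z$ in compact
subsets of ${\bf C}$,
\begin{align}
e^{-P^\ep(z)}Z^\ep_q(z)\ &\to\ Z_q(z):=\cN_q(g)\,z^q\,D_{qg}(\ka)\,e^{-P(\ka)},
\label{main1}\\
e^{-P^\ep(z)}Y^\ep_m(z)\ &\to\ Y_m(z):=D_m(\ka)\,e^{-P(\ka)}.\label{main2}
\end{align}
\end{theorem}

The substitution $r=(2/g)e^{gs/2}$ turns (\ref{ode}) with $p=qg$ into the
eigenvalue equation for the oscillator
\[
-\Delta+(gr/2)^{2/g-2}\quad\hbox{on }{\bf R}^2,
\]
with angular momentum $q$ and eigenvalue $-\ka$. The Wronskian vanishes exactly
when the solution regular at $r=0$ decays at infinity. Hence the nonzero roots of
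$Z_q$ are the purely imaginary numbers $\pm i\G(g)\sqrt{E}$, where $E$ runs over
the energy levels in that sector.

On a circle of length $L$ the parameter $z$ is proportional to $L^{1-g}$. The
infrared problem is therefore the limit $z\to\infty$.

\begin{theorem}\label{irthm}
Let $0<g<1$ and let $z\to+\infty$.
\begin{enumerate}
\item There is a polynomial $R$ of degree at most $N$, with $R(0)=0$, such that
\begin{equation}
\log Z_0(z)=F(\ka)+R(\ka)+\tfrac12\log g+o(1),
\end{equation}
where
\begin{equation}\label{Fdef}
F(\ka)=\begin{cases}
\pi^{-1/2}\,\G(\rho-\frac12)\,\G(1-\rho)\,\ka^\rho&\hbox{if }\rho\notin{\bf Z},\\[3pt]
-2\rho\binom{1/2}{\rho}\,\ka^\rho\log\ka&\hbox{if }\rho\in{\bf Z}.
\end{cases}
\end{equation}
\item For each $q$ we have $Z_q/Z_0\to1$.
\item For each $m$ we have $Y_m/Z_0=\cN_m(1/g)\,\tilde z^{\,m}(1+o(1))$, where
\begin{equation}\label{dual}
\frac{\tilde z}{\G(1+1/g)}=\Bigl(\frac z{\G(1+g)}\Bigr)^{-1/g}.
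\end{equation}
\end{enumerate}
\end{theorem}

Since $\ka^\rho$ is proportional to $L$, the function $F$ gives the free energy.
The polynomial $R$ reflects the choice of counterterm. The constant
$\frac12\log g$ is the change in the Affleck--Ludwig boundary entropy \cite{AL}
between the Neumann and Dirichlet boundary conditions. In part 3,
$\cN_m(1/g)\tilde z^{\,m}$ is the partition function of $m$ equal charges with
exponent $1/g$ and activity $\tilde z$. These are the instantons of Schmid's
duality \cite{Sch}, and (\ref{dual}) is their exact activity.

We turn to earlier work. The flow between the two boundary conditions was
computed by the thermodynamic Bethe ansatz in Fendley, Saleur and Warner
\cite{FSW}. Fendley, Lesage and Saleur \cite{FLS} expanded the Coulomb integrals
in Jack polynomials, which gives convergent series for $g<1/2$. The exact duality
is discussed in \cite{FS98}. The spectral determinant was found by Dorey and
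Tateo \cite{DT} and by Bazhanov, Lukyanov and Zamolodchikov \cite{BLZs}. The
argument of \cite{BLZs} characterizes the partition function by functional
relations, together with analytic and asymptotic properties conjectured in
\cite{BLZ2}. The range $g\ge1/2$ is reached in this literature by taking analytic
continuation as the definition of the model.

On the constructive side, Lacoin, Rhodes and Vargas \cite{LRV} proved that the
one dimensional model can be renormalized for all $g<1$. See also Vihko
\cite{Vih}, who uses a Mayer expansion of the kind used below. These works do not
compute the limit. So the formulas in Theorems \ref{uvthm} and \ref{irthm} are
predictions from physics, and what we contribute is their proof for the
renormalized measure. We know of no earlier one.

Our method starts from the idea of Dimock and Hurd \cite{DH}. One expands the
effective interaction in Fourier modes under constant shifts of the field. The
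charged modes contract under the fluctuation integral. The neutral mode depends
only on the gradient, and so it contracts after a constant is extracted. We
observe that on the circle these estimates hold for {\it complex} $g$. Each
renormalized Taylor coefficient is then holomorphic in $g$ across all the
thresholds, and is determined by its values at small $g$. There the Jack series
solves a difference equation, which we identify as the Mellin transform of
(\ref{ode}). No Bethe ansatz or assumption about zeros is needed.

\bigskip

There are two further results for $g<1/2$. The first concerns
$\mu_\ep=e^{gG_\ep(0)/2}\int e^{iX_\ep(x)}dx$. Its limit $\mu$ is the total mass of
imaginary multiplicative chaos on the circle \cite{JSW}. For real chaos the law
of the mass is given by the Fyodorov--Bouchaud formula, proved by Remy
\cite{Rem}. In the imaginary case there are tail bounds \cite{JSW} and results on
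the existence of a density \cite{AJJ}. We determine the law.

\begin{corollary}\label{chaos}
Let $0<g<1/2$. Then $\mu_\ep$ converges in law to a variable $\mu$ with
\begin{equation}\label{law}
\bE\exp\bigl(2z\,\real(e^{i\theta}\mu)\bigr)=\sum_{q\in{\bf Z}}e^{iq\theta}\,
\cN_{|q|}(g)\,z^{|q|}\,D_{|q|g}\bigl(z^2/\G(g)^2\bigr).
\end{equation}
With $a=\pi^{-1/2}\G(\rho-\frac12)\G(1-\rho)\G(g)^{-2\rho}$ we have
\begin{equation}\label{tail}
\lim_{\la\to\infty}(2\la)^{-1/g}\log{\bf P}(|\mu|>\la)
=-g\Bigl(\frac{1-g}a\Bigr)^{(1-g)/g}.
\end{equation}
\end{corollary}

The second concerns the Anderson--Yuval gas \cite{AY}, which represents the
anisotropic Kondo problem. Let $\eta$ be a function on the circle with values
$\pm1$ and mean $\bar\eta$. Let it have jumps $2\si_i$ at the points
$x_1<\dots<x_{2n}$. Define
\begin{equation}\label{Tdef}
T(p,y)=\sum_{n\ge0}y^{2n}\int_{x_1<\dots<x_{2n}}\ \sum_\eta e^{-i\pi p\bar\eta}
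\prod_{i<j}|e^{ix_i}-e^{ix_j}|^{2g\si_i\si_j}\,dx,
\end{equation}
where the inner sum is over the two functions with the given jump points. A real
magnetic field corresponds to imaginary $p$.

\begin{theorem}\label{kondo}
Let $0<g<1/2$ and $\real p\ge0$, and put $\ka=-\bigl(y\,\G(1-g)/2\pi\bigr)^2$. Then
\begin{equation}\label{TQ}
T(p,y)\,D_p(\ka)=e^{i\pi p}D_p(e^{2\pi ig}\ka)+e^{-i\pi p}D_p(e^{-2\pi ig}\ka).
\end{equation}
\end{theorem}

A relation of this form between the two gases was proposed by Fendley and Saleur
\cite{FS95}. It was derived as an operator identity in \cite{BLZ3}, and our proof
is an elementary version of that mechanism. We do not treat the Kondo gas for
$g\ge1/2$. Nor do we address the formula of \cite{FLZZ} for the expectations of
general exponential fields.

\section{Estimates on the RG flow}

In this section we integrate out the field one scale at a time. We use the
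continuous flow of Brydges and Kennedy \cite{BK}. In it the interaction is a sum
over configurations of charges, and the Fourier index of \cite{DH} becomes the
total charge.

The parameter $g$ may be complex, with $|{\rm Im}\,g|<1$ and
$\gamma=\real g\in(0,1)$. The letter $c$ denotes constants which depend on $\chi$
and are locally uniform in $g$. They do not depend on $\ep$, on the scale, or on
the number of charges.

\subsection{Fluctuation}

The slice covariance is $C_t=-\pa_tG_t$, for $0<t\le1$. Note that $G_1=0$. By Lemma
\ref{cov} in the appendix, $C_t$ is positive semidefinite and
\begin{equation}\label{Cbound}
C_t(0)\ge\frac2t-c,\qquad
|\pa^jC_t(x)|\le\frac c{t^{1+j}}\Bigl(1+\frac{|x|}t\Bigr)^{-3}\quad(j\le2).
\end{equation}
Here $|x|$ is the distance to $0$ on the circle.

A {\it configuration} is a list $\xi=((x_1,\si_1),\dots,(x_n,\si_n))$ with
$\si_i=\pm1$. Its charge is $q(\xi)=\sum\si_i$, and its diameter is
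$d(\xi)=\max|x_i-x_j|$. We write
\[
\phi(\xi)=\sum_i\si_i\phi(x_i),\qquad
C_t(\xi,\xi')=\sum_{i,j}\si_i\si'_j\,C_t(x_i-x'_j).
\]
The symbol $\int d\xi$ stands for the sum over signs and the integral over
positions.

Suppose first that $g$ is real. For $\ep\le t\le1$ write $X_\ep=X_{\ep,t}+X_t$ with
independent summands, the first having covariance $g(G_\ep-G_t)$. Define the Taylor
series $V_t=\sum_{n\ge1}z^nV_t^n$ by
\begin{equation}\label{Vdef}
e^{V_t(\phi)}=\bE\exp\Bigl(2z\,e^{gG_\ep(0)/2}\int\cos(\phi+X_{\ep,t})\,dx\Bigr).
\end{equation}
The right side solves a heat equation in finitely many Fourier modes. Hence
\[
\pa_tV_t=\frac g2\bigl(\Delta_{C_t}V_t+C_t(V_t',V_t')\bigr),
\]
where the functional Laplacian $\Delta_{C_t}$ multiplies $e^{i\phi(\xi)}$ by
$-C_t(\xi,\xi)$. Solving order by order with Duhamel's formula gives
\[
V^n_t(\phi)=\int v_t^n(\xi)\,e^{i\phi(\xi)}\,d\xi,\qquad v_t^1=e^{gG_t(0)/2},
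\]
and for $n\ge2$
\begin{equation}\label{flow}
v^n_t(\xi)=-\frac g2\sum_{n'+n''=n}\int_\ep^t
m_{s,t}(\xi)\,C_s(\xi',\xi'')\,v_s^{n'}(\xi')\,v_s^{n''}(\xi'')\,ds .
\end{equation}
Here $\xi'$ consists of the first $n'$ entries of $\xi$, $\xi''$ consists of the
rest, and
\[
m_{s,t}(\xi)=\exp\Bigl(-\frac g2\int_s^tC_r(\xi,\xi)\,dr\Bigr).
\]

These formulas define $v_t^n$ for complex $g$, as an entire function of $g$. Let
$\bar v^n_t$ be defined by the same recursion with $\ep=0$ and with every factor
replaced by its absolute value. Both $v$ and $\bar v$ are translation invariant,
and $|v^n_t|\le\bar v^n_t$.

If (\ref{flow}) is unfolded completely, $\ep$ appears only as a lower limit of
integration. So by dominated convergence, $v_t^n$ converges as $\ep\to0$ in every
weighted $L^1$ norm in which $\bar v_t^n$ is finite.

\subsection{Norms}

At scale $t$ we use
\begin{equation}
\|v\|_t=\int w_t(\xi)\,|v(\xi)|\,d\xi,\qquad
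w_t(\xi)=\begin{cases}1+d(\xi)/t&\hbox{if }q(\xi)\ne0,\\
d(\xi)/t&\hbox{if }q(\xi)=0.\end{cases}
\end{equation}
The smaller weight in the neutral sector corresponds to extracting the constant
\[
e^n_t=\int_{q(\xi)=0}v^n_t(\xi)\,d\xi,
\]
which vanishes for odd $n$. Indeed, for neutral $\xi$ we have
$|e^{i\phi(\xi)}-1|\le n\,d(\xi)\|\phi'\|_\infty$, whether or not $\phi$ winds.
Therefore
\begin{equation}\label{extract}
|V^n_t(\phi)-e^n_t|\le(1+n\|\phi'\|_\infty)\,\|v^n_t\|_t .
\end{equation}

\subsection{Charged and neutral sectors}

\begin{lemma}\label{contract}
For a configuration of $n$ charges and $0<s\le t\le1$ we have
$|m_{s,t}(\xi)|\le1$ and
\begin{equation}\label{gain}
|m_{s,t}(\xi)|\,w_t(\xi)\le e^{cn}\Bigl(\frac st\Bigr)^\gamma
\Bigl(1+\frac{d(\xi)}s\Bigr).
\end{equation}
\end{lemma}

\re In the charged case this is the complex translation bound of \cite{DH},
applied to a single exponential.
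\bigskip

\pr The first bound holds because $C_r(\xi,\xi)\ge0$. Write $d=d(\xi)$. If $\xi$ is
neutral, then $w_t=(s/t)(d/s)$ and (\ref{gain}) follows. If $\xi$ is charged and
$s+d>t$, then $w_t\le2(s+d)/t=2(s/t)(1+d/s)$, and again we are done.

Now let $q=q(\xi)\ne0$ and $s+d\le t$, so that $w_t\le2$. Apply positivity to $\xi$
with an extra charge $-{\rm sign}(q)$ placed at $x_1$. Together with
(\ref{Cbound}) this gives
\begin{align*}
C_r(\xi,\xi)&\ge2\,{\rm sign}(q)\sum_i\si_iC_r(x_i-x_1)-C_r(0)\\
&\ge(2|q|-1)\,C_r(0)-\frac{cnd}{r^2}\ \ge\ \frac2r-c-\frac{cnd}{r^2}.
\end{align*}
Integrate this over $[s+d,t]$, and use $C_r(\xi,\xi)\ge0$ on $[s,s+d]$. We obtain
$|m_{s,t}|\le e^{cn}((s+d)/t)^\gamma$, which implies (\ref{gain}).
\QED

The next lemma says that a small neutral configuration couples weakly to
anything else. We write $\xi''+\tau$ for $\xi''$ rotated by $\tau$.

\begin{lemma}\label{join}
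If $\xi',\xi''$ have $n',n''$ charges, then
\begin{equation}
\int|C_s(\xi',\xi''+\tau)|\Bigl(1+\frac{d(\xi',\xi''+\tau)}s\Bigr)d\tau
\le c\,n'n''\,w_s(\xi')\,w_s(\xi''),
\end{equation}
where $d(\xi',\xi''+\tau)$ is the diameter of the combined configuration.
\end{lemma}

\pr Let $d',d''$ be the two diameters. Put $j'=1$ if $\xi'$ is neutral and
$d'\le s$, and $j'=0$ otherwise. In both cases
\begin{equation}\label{jw}
(d'/s)^{j'}(1+d'/s)\le2\,w_s(\xi').
\end{equation}
When $j'=1$ we use the identity
$\sum_i\si_i'h(x_i')=\sum_i\si_i'\int_{x_1'}^{x_i'}h'$, with arcs of length at most
$d'$. We treat $\xi''$ in the same way.

Then $|C_s(\xi',\xi''+\tau)|$ is at most a sum of $n'n''$ terms, each an average of
\[
(d')^{j'}(d'')^{j''}\,|\pa^{j'+j''}C_s(u-v-\tau)|
\]
over points with $|u-x_1'|\le d'$ and $|v-x_1''|\le d''$. For such points the
combined diameter is at most $2d'+2d''+|u-v-\tau|$. By (\ref{Cbound}),
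\[
\int|\pa^jC_s(x)|\,(1+|x|/s)\,dx\le cs^{-j}.
\]
Integrating over $\tau$ and using (\ref{jw}) for both configurations gives the
result.
\QED

\begin{lemma}\label{kernels}
For $n\ge1$ and $0<t\le1$,
\begin{equation}\label{k1}
\|\bar v^n_t\|_t\le c^n\,t^{n(1-\gamma)-1}.
\end{equation}
If $n(1-\gamma)>1$, then also
\begin{equation}\label{k2}
\int\bar v^n_t(\xi)\,d\xi\le\frac{c^n\,t^{n(1-\gamma)-1}}{n(1-\gamma)-1}.
\end{equation}
\end{lemma}

\pr Define
\[
a_n=\sup_t\ n\,t^{1-n(1-\gamma)}\|\bar v^n_t\|_t,\qquad
b_n=\sum_{n'+n''=n}a_{n'}a_{n''}.
\]
Since $G_t(0)\le2\log(1/t)+2$, we have $a_1\le c$.

Integrate the recursion for $\bar v^n_t$ against a weight. By translation
invariance we may average over a rotation of $\xi''$ and apply Lemma \ref{join}.
With (\ref{gain}) this yields
\begin{equation}\label{small}
\|\bar v_t^n\|_t\le e^{cn}b_n\int_0^t\Bigl(\frac st\Bigr)^\gamma s^{n(1-\gamma)-2}ds
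=\frac{e^{cn}\,b_n\,t^{n(1-\gamma)-1}}{(n-1)(1-\gamma)}.
\end{equation}
If $n(1-\gamma)>1$ we may instead use only $|m_{s,t}|\le1$ and $1+d/t\le1+d/s$. This
yields
\begin{equation}\label{large}
\int\Bigl(1+\frac{d(\xi)}t\Bigr)\bar v^n_t(\xi)\,d\xi
\le\frac{c\,b_n\,t^{n(1-\gamma)-1}}{n(1-\gamma)-1}.
\end{equation}

We use (\ref{small}) for the finitely many $n<2/(1-\gamma)$, and (\ref{large}) for
all other $n$. The result is $a_n\le cb_n$ for all $n\ge2$, with one constant $c$.
Comparison with the Catalan numbers gives $a_n\le(4c)^{n-1}a_1^n$. This proves
(\ref{k1}), and then (\ref{k2}) follows from (\ref{large}).
\QED

\subsection{Summary}

We now fix an integer $N\ge0$ and let $g$ vary in the connected set
\[
U_N=\Bigl\{0<\real g<1-\frac1{2N+2},\quad|{\rm Im}\,g|<1\Bigr\}.
\]
Every $g\in(0,1)$ lies in $U_N$ for $N=\lfloor\rho\rfloor$. Let $P^\ep$ be the Taylor
polynomial of $\log Z_0^\ep$ of degree $2N$, and put
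$\hat Z^\ep=e^{-P^\ep}Z^\ep(z,\theta,m)$.

\begin{theorem}\label{rg}
Fix $m$.
\begin{enumerate}
\item Each Taylor coefficient of $\hat Z^\ep$ in $z$ converges as $\ep\to0$,
uniformly in $\theta$. The limit is holomorphic in $g\in U_N$.
\item For real $g\in U_N$, $\hat Z^\ep$ converges uniformly in $\theta$ and on
compact sets of $z\in{\bf C}$.
\end{enumerate}
\end{theorem}

\pr Since $X_1=0$, we have $\log Z^\ep=\sum_nz^nV^n_1(\theta+mx)$ as a Taylor series.
By (\ref{extract}) and (\ref{k1}), each $V^n_1(\theta+mx)-e^n_1$ converges as
$\ep\to0$. By (\ref{k2}), so does $e^n_1$ for even $n\ge2N+2$. These quantities are
entire in $g$ and locally bounded in $U_N$, uniformly in $\ep$. Their limits are
therefore holomorphic.

The remaining constants $e^2_1,\dots,e_1^{2N}$ occur in the same way in
$\log Z^\ep$ and in $P^\ep$, so they cancel from $\hat Z^\ep$. Each coefficient of
$\hat Z^\ep$ is thus a polynomial in the convergent quantities and in averages over
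$\theta$ of their products. This proves part 1.

For part 2 it now suffices to bound $\hat Z^\ep$ on each disc $|z|\le r$, uniformly
in small $\ep$ and in $\theta$. Choose $t$ so that $crt^{1-g}\le1/2$, with $c$ as in
Lemma \ref{kernels}. For $\ep<t$ the series for $V_t(\phi)$ converges on the disc,
and so (\ref{Vdef}) holds there. With $E^\ep(z)=\sum_{n\le2N}e^n_tz^n$, we have from
(\ref{extract}), (\ref{k1}) and (\ref{k2}) that
\[
|V_t(\phi)-E^\ep(z)|\le c_t\,(1+\|\phi'\|_\infty),
\]
where $c_t$ is independent of $\ep$. Consequently
\[
|e^{-E^\ep}Z^\ep|=\bigl|\bE\,e^{V_t(\theta+mx+X_t)-E^\ep}\bigr|
\le\bE\,e^{c_t(1+|m|+\|X_t'\|_\infty)}.
\]
This is finite because $X_t$ is a Gaussian trigonometric polynomial.

In particular $e^{-E^\ep}Z_0^\ep$ is uniformly bounded and equals $1$ at $z=0$. Its
logarithm then has bounded Taylor coefficients, so the polynomial $P^\ep-E^\ep$ has
bounded coefficients. The bound on $\hat Z^\ep$ follows.
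\QED

\section{The exact solution for $g<1/2$}

\subsection{The Coulomb gas}

In this subsection $g$ is real and $0<g<1/2$. Put
\[
B(\xi)=\prod_{i<j}|e^{ix_i}-e^{ix_j}|^{2g\si_i\si_j}.
\]
Without any cutoff, define
\begin{equation}\label{gas}
Z_q^0(z)=\sum_n\frac{z^n}{n!}\int_{q(\xi)=q}B(\xi)\,d\xi,\qquad
Y^0_m(z)=\sum_n\frac{z^n}{n!}\int_{q(\xi)=0}e^{im\sum\si_ix_i}B(\xi)\,d\xi,
\end{equation}
where $n$ is the number of charges in $\xi$. Let
\[
u(t)=\frac{\G(t+g)}{\G(g)\G(t+1)}
=\frac{\sin\pi g}{\pi}\int_0^1x^{t+g-1}(1-x)^{-g}\,dx .
\]
The integral shows that $|u(t+p)|\le u(t)$ for $t\ge0$ and $\real p\ge0$. Define
\begin{equation}\label{Adef}
A_p(z^2)=\sum_{n\ge0}z^{2n}\sum_{\la_1\ge\dots\ge\la_n\ge0}\ \prod_{i=1}^nu(t_i)\,u(t_i+p),
\qquad t_i=\la_i+g(n-i),
\end{equation}
where the $\la_i$ are integers. Since $u(t)\le c(1+t)^{g-1}$, the coefficient of
$z^{2n}$ is at most
\begin{equation}\label{Abound}
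\prod_{k=0}^{n-1}\sum_{j\ge0}u(j+gk)^2\le c^n\,(n!)^{2g-1}
\end{equation}
in absolute value. So $A_p$ is entire in $z$, with bounds uniform in $\real p\ge0$.

\begin{lemma}\label{jack}
The integrals in (\ref{gas}) converge absolutely, and
\[
Z_q^0(z)=\cN_q(g)\,z^qA_{qg}(z^2),\qquad Y_m^0(z)=A_m(z^2).
\]
\end{lemma}

\re This is the expansion of \cite{FLS}. We include the argument in order to fix
the constants.
\bigskip

\pr We quote the following facts about the Jack polynomials $J_\la$ with parameter
$1/g$, in the monic normalization (\cite[VI.10]{Mac}, \cite[Chapter 12]{For}).
They are homogeneous with real coefficients. In $n$ variables they vanish if $\la$
has more than $n$ parts, and multiplication by the product of the variables adds
$1$ to each $\la_i$. There are constants $\beta_\la>0$ such that for $r<1$ and
variables of modulus one
\begin{equation}\label{cauchy}
\prod_{i,j}(1-r\zeta_i\zeta'_j)^{-g}=\sum_\la r^{|\la|}\beta_\la J_\la(\zeta)J_\la(\zeta').
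\end{equation}
Finally, they are orthogonal for the weight
$\frac1{n!}\prod_{i<j}|\zeta_i-\zeta_j|^{2g}$ on the $n$-torus, and their squared
norms $h^{(n)}_\la$ satisfy
\[
\beta_\la h_\la^{(n)}=\cN_n(g)\prod_{i=1}^n\prod_{j=1}^{\la_i}
\frac{g(n-i+1)+j-1}{g(n-i)+j}.
\]
Since $\cN_n(g)=\prod_{k=0}^{n-1}u(gk)$, the last formula reads
\begin{equation}\label{norm}
\beta_\la h_\la^{(n)}=\prod_{i=1}^nu(\la_i+g(n-i)).
\end{equation}

Consider $n+q$ positive charges at points $\zeta_i$ and $n$ negative charges at
points $\zeta'_j$. Replace each factor $|\zeta_i-\zeta'_j|^{-2g}$ in $B$ by
$|1-r\zeta_i\bar\zeta'_j|^{-2g}$. Expand by (\ref{cauchy}) and by its complex
conjugate. By orthogonality, the coefficient of $z^{2n+q}$ in $Z_q^0$ becomes
\[
\sum_\la r^{2|\la|}\beta_\la^2\,h_\la^{(n)}h_\la^{(n+q)}
=\cN_q(g)\sum_\la r^{2|\la|}\prod_{i=1}^nu(t_i)\,u(t_i+qg).
\]
This is bounded as $r\uparrow1$, so by Fatou's lemma $B$ is integrable. Since
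$|1-r\zeta|\ge\sqrt r\,|1-\zeta|$ for $|\zeta|=1$, dominated convergence then gives
the formula for $Z^0_q$.

For $Y^0_m$ the extra factor is $\prod_i\zeta_i^m\prod_j\bar\zeta_j'^{\,m}$.
Orthogonality now pairs $\la$ with $\nu=\la+(m,\dots,m)$, and
$h_\nu^{(n)}=h_\la^{(n)}$. The term indexed by $\la$ is
$r^{|\la|+|\nu|}\beta_\la h_\la^{(n)}\beta_\nu h_\nu^{(n)}$. Use (\ref{norm}) and let
$r\uparrow1$.
\QED

\subsection{The differential equation}

We first construct $D_p$ for $g\in U_N$ and $\real p>-\real g$. At $-\infty$ we take
\begin{equation}\label{fseries}
f(s)=\sum_{j,k\ge0}f_{jk}\,\ka^k\,e^{(p/2+j+kg)s},
\end{equation}
where $f_{00}=1$ and
\[
(j+kg)(j+kg+p)f_{jk}=f_{j-1,k}+f_{j,k-1},
\]
with terms of negative index omitted. Then $|f_{jk}|\le c^{j+k}/((j+k)!)^2$, locally
uniformly in $(g,p)$. So the series converges everywhere and solves (\ref{ode}).

At $+\infty$ we apply Lemma \ref{lg} of the appendix with $Q=e^s+\ka e^{gs}$ and
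$b=p^2/4$. Its hypotheses hold on a half line, locally uniformly in the
parameters. Moreover $\sqrt Q-S'=O(e^{(1/2-(N+1)(1-\gamma))s})$, which is
integrable for $g\in U_N$. Thus $\psi$ exists, and $D_p(\ka)$ is jointly holomorphic
in $(\ka,g,p)$.

At $\ka=0$ the solutions are Bessel functions:
\[
f_0=\G(1+p)\,I_p(2e^{s/2}),\qquad\psi_0=\frac2{\sqrt\pi}\,K_p(2e^{s/2}).
\]
This gives $D_p(0)=1$.

Increasing $N$ in (\ref{Sdef}) multiplies every $D_p$ by the same factor. This
factor is the exponential of a polynomial in $\ka$, without constant term, of
degree at most the new $N$. So for $g<1/2$ the product $D_pe^{-P}$ may be computed
from the determinant with $N=0$, provided $P$ keeps its degree.

\begin{lemma}\label{mellin}
Let $0<g<1/2$, $N=0$ and $\real p\ge0$. Then $A_p(z^2)=D_p(\ka)$ with
$\ka=z^2/\G(g)^2$.
\end{lemma}

\pr By analyticity we may take $p$ real and positive. Let $W=f'\psi-f\psi'$. From
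$(\psi/f)'=-W/f^2$ we see that $\psi$ and $\psi'$ are $O(e^{-ps/2})$ as
$s\to-\infty$, and that $\psi/\psi_0\to D_p(\ka)$ there. As $s\to+\infty$ we have
$\psi/\psi_0\to1$. In particular $\psi/\psi_0$ is bounded.

For $t>0$ put
\[
M(t)=\int_{-\infty}^\infty e^{(t+p/2)s}\,\psi(s)\,ds .
\]
Two integrations by parts in (\ref{ode}) give
\begin{equation}\label{Mrec}
t(t+p)\,M(t)=M(t+1)+\ka M(t+g).
\end{equation}
For $\ka=0$ the transform is $M_0(t)=\pi^{-1/2}\G(t)\G(t+p)$.

The ratio $H=M/M_0$ is the average of $\psi/\psi_0$ with respect to the probability
density $e^{(t+p/2)s}\psi_0(s)/M_0(t)$. This density escapes to $+\infty$ as
$t\to\infty$, and to $-\infty$ as $t\downarrow0$. So $H$ is bounded and continuous on
$[0,\infty)$, with $H(\infty)=1$ and $H(0)=D_p(\ka)$.

Dividing (\ref{Mrec}) by $M_0(t+1)$ we find
\[
H(t)=H(t+1)+z^2\,u(t)\,u(t+p)\,H(t+g),
\]
and this holds at $t=0$ by continuity. Summing over $t,t+1,\dots$ gives
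\[
H(t)=1+z^2\sum_{j\ge0}u(t+j)\,u(t+j+p)\,H(t+j+g).
\]
Iterate this equation starting from $t=0$. The term of order $z^{2n}$ has summation
indices $j_1,\dots,j_n$. With $\la_n=j_1$, $\la_{n-1}=j_1+j_2$, and so on, it is the
corresponding term of (\ref{Adef}). The remainder tends to zero by (\ref{Abound}).
\QED

\section{The ultraviolet problem}

\noindent{\bf Proof} (of Theorem \ref{uvthm}): Fix $N$. By part 2 of Theorem
\ref{rg}, the left sides of (\ref{main1}) and (\ref{main2}) converge for real
$g\in U_N$. It remains to identify the Taylor coefficients of the limits.

Fix an order $n$. The coefficient of $z^n$ in $Z^\ep_q$ or $Y^\ep_m$ is given by
(\ref{gas}) with $B$ replaced by
\[
B^\ep(\xi)=\exp\Bigl(-g\sum_{i<j}\si_i\si_jG_\ep(x_i-x_j)\Bigr).
\]
By Lemma \ref{cov}, $B^\ep\to B$ at distinct points. The same lemma bounds $B^\ep$ by
a constant times $\prod_{i<j}|x_i-x_j|^{-c_0g}$, where $c_0$ depends only on $\chi$.
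By H\"older's inequality this is integrable if $c_0gn^2<1$.

So for all sufficiently small $g>0$, depending on $n$, the coefficients up to
order $n$ converge to those of (\ref{gas}). Lemmas \ref{jack} and \ref{mellin} then
show that (\ref{main1}) and (\ref{main2}) hold through order $z^n$ for these $g$.

Now let $g$ vary in $U_N$. The limiting coefficients on the left are holomorphic,
by part 1 of Theorem \ref{rg}. The coefficients on the right are holomorphic,
since $D_p(\ka)$ is jointly holomorphic in $(\ka,g,p)$. The two agree on an
interval, and hence on all of $U_N$. As $n$ was arbitrary, the theorem follows.
\QED

\section{The infrared problem}

Theorem \ref{irthm} reduces to the behavior of $D_p$ for large positive $\ka$. Here
$g$ is real and $N=\lfloor\rho\rfloor$. Define
\begin{equation}
\Omega(\ka)=\lim_{s\to\infty}\Bigl(\int_{-\infty}^s\sqrt{e^u+\ka e^{gu}}\,du-S(s)\Bigr).
\end{equation}

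\begin{lemma}\label{asym}
For fixed $p\ge0$, as $\ka\to+\infty$,
\begin{equation}\label{Dasym}
D_p(\ka)=\sqrt g\ e^{\Omega(\ka)}\,\frac{\G(1+p/g)}{\G(1+p)}
\Bigl(\frac{g^2}\ka\Bigr)^{p/2g}(1+o(1)).
\end{equation}
\end{lemma}

\pr Put $\delta=\ka^{-1/g}$ and $s=v+\log\delta$. Then (\ref{ode}) becomes
\[
\psi''=(p^2/4+Q_\delta)\,\psi,\qquad Q_\delta(v)=e^{gv}+\delta e^v .
\]
We have $|Q_\delta'|,|Q_\delta''|\le Q_\delta$ and $Q_\delta\ge e^{gv}$. So for every
$\delta\in[0,1]$, Lemma \ref{lg} gives a solution
\begin{equation}\label{unif}
\varphi_\delta(v)=Q_\delta^{-1/4}\exp\Bigl(-\int_{-\infty}^v\sqrt{Q_\delta}\Bigr)
(1+\varepsilon_\delta(v)),
\end{equation}
where $|\varepsilon_\delta|$ and $|Q_\delta^{-1/2}\varepsilon_\delta'|$ are at most
$c\,e^{-gv/2}$ for $v\ge0$, uniformly in $\delta$. Comparing normalizations at
$+\infty$ shows that $\psi=e^{\Omega(\ka)}\varphi_\delta$ for $\delta>0$.

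The initial data $(\varphi_\delta(0),\varphi_\delta'(0))$ are bounded. Any limit
point as $\delta\to0$ gives a solution of the equation with $\delta=0$ which obeys
(\ref{unif}). There is only one such solution. Therefore $\varphi_\delta$ converges,
with its derivative, to
\[
\varphi_0(v)=\frac2{\sqrt{\pi g}}\,K_{p/g}\Bigl(\frac2g\,e^{gv/2}\Bigr).
\]

By (\ref{fseries}), $\delta^{-p/2}f$ converges with its derivative to the solution
of the same equation which is asymptotic to $e^{pv/2}$. This solution is
\[
\G(1+p/g)\,g^{p/g}\,I_{p/g}\Bigl(\frac2g\,e^{gv/2}\Bigr).
\]
The Wronskian of the two Bessel functions with respect to $v$ is $g/2$.
Substituting in (\ref{Ddef}) gives (\ref{Dasym}).
\QED

\noindent{\bf Proof} (of Theorem \ref{irthm}): From (\ref{Dasym}) with $p=qg$ and
with $p=0$,
\[
\frac{Z_q}{Z_0}\sim\cN_q(g)\,z^q\,\frac{q!}{\G(1+qg)}\Bigl(\frac{g\,\G(g)}z\Bigr)^q=1 .
\]
With $p=m$ we find
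\[
\frac{Y_m}{Z_0}\sim\frac{\G(1+m/g)}{m!}\Bigl(\frac{\G(1+g)}z\Bigr)^{m/g}
=\cN_m(1/g)\,\tilde z^{\,m}.
\]
These are parts 2 and 3.

We also have $\log Z_0=\Omega-P+\frac12\log g+o(1)$, so for part 1 it remains to
compute $\Omega$. Put $s=v+2\rho\log\ka$ and $\alpha_k=\frac12-k(1-g)$. Then
\[
\sqrt{e^s+\ka e^{gs}}=\ka^\rho\sqrt{e^v+e^{gv}},\qquad
\ka^ke^{\alpha_ks}=\ka^\rho e^{\alpha_kv}.
\]

Suppose $\rho$ is not an integer, so that no $\alpha_k$ vanishes. The lower limits
in (\ref{Sdef}) contribute to $\Omega$ a polynomial of degree at most $N$ without
constant term. What remains is $\ka^\rho$ times the finite part of
$\int\sqrt{e^v+e^{gv}}\,dv$. With $x=e^{(1-g)v}$ this finite part is that of a beta
integral:
\[
2\rho\ {\rm f.p.}\!\int_0^\infty x^{\rho-3/2}(1+x)^{1/2}\,dx
=2\rho\,\frac{\G(\rho-\frac12)\,\G(-\rho)}{\G(-\frac12)}
=\frac{\G(\rho-\frac12)\,\G(1-\rho)}{\sqrt\pi}.
\]

If $\rho=N$ is an integer, the last term of $S$ is
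$\binom{1/2}N\ka^N(v+2\rho\log\ka)$. It produces the logarithm in (\ref{Fdef}). The
finite part is now a multiple of $\ka^N$ and goes into $R$.
\QED

\noindent{\bf Proof} (of Corollary \ref{chaos}): Here $N=0$ and
$Z^\ep(z,\theta,0)=\bE\exp(2z\,\real(e^{i\theta}\mu_\ep))$. By Theorem \ref{rg} this
converges for all real $z$ and $\theta$. So $\mu_\ep$ converges in law, together with
its Laplace transform. The limit is smooth and even in $\theta$, and its Fourier
coefficients are given by Theorem \ref{uvthm}. This is (\ref{law}).

Averaging over $\theta$ gives $Z_0(z)=\bE\,I_0(2z|\mu|)$. For each $\delta>0$ we have
$I_0(x)\le e^x\le c_\delta I_0((1+\delta)x)$ on $x\ge0$. Theorem \ref{irthm} therefore
implies
\[
\log\bE\,e^{2z|\mu|}\sim a\,z^{1/(1-g)}\qquad(z\to\infty).
\]
Kasahara's Tauberian theorem \cite{Kas} states that for a nonnegative variable $X$,
if $\log\bE e^{zX}\sim az^\alpha$ with $\alpha>1$, then
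$-\log{\bf P}(X>x)\sim\sup_{z>0}(zx-az^\alpha)$. Taking $X=2|\mu|$ and evaluating the
supremum gives (\ref{tail}).
\QED

\section{The Kondo problem}

\noindent{\bf Proof} (of Theorem \ref{kondo}): Alternating configurations are
neutral. So by Lemma \ref{jack} the series (\ref{Tdef}) is entire in $y$ and $p$, and
each coefficient is bounded by a constant times $e^{\pi|p|}$. Put
$\omega=e^{i\pi g}$ and $y=(\omega^{-1}-\omega)z$. By the reflection formula for $\G$,
the $\ka$ of the theorem is then $z^2/\G(g)^2$.

We first show that for every integer $q\ge0$
\begin{equation}\label{TZ}
T(qg,y)\,Z_q^0(z)=Z^0_q(\omega z)+Z^0_q(\omega^{-1}z).
\end{equation}
Let $\eta$ have jumps $2\si_i$ at $x_i$, and let $\xi'=((x'_j,\si'_j))$ have charge
$q$. With principal branches, define
\[
\Phi=\prod_{i,j}\bigl(1-e^{i(x_j'-x_i)}\bigr)^{2g\si_i\si'_j}.
\]
Rotate $\xi'$ by $\tau$ and regard $\Phi$ as a function of $e^{i\tau}$. It extends
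holomorphically to the unit disc, with value $1$ at the center. For almost all
configurations its singularities on the circle are distinct and of order $2g<1$,
so its average over $\tau$ is $1$. Since $B(\xi')$ is rotation invariant, we may insert
$\Phi$ in the integrals for the product on the left of (\ref{TZ}).

The modulus of $\Phi$ supplies the interaction between the two families. The
integrand then has modulus $B$ of the combined configuration. This is integrable,
which justifies the use of Fubini's theorem.

To find the phase, note that $\arg(1-e^{iv})=(v-\pi)/2$ for $0<v<2\pi$. The function
\[
x'\mapsto\sum_i\si_i\bigl(((x'-x_i)\bmod2\pi)-\pi\bigr)
\]
is piecewise constant, has mean zero, and jumps by $-2\pi\si_i$ at $x_i$. It
therefore equals $-\pi(\eta(x')-\bar\eta)$. Hence
\[
\Phi/|\Phi|=e^{i\pi qg\bar\eta}\prod_j\omega^{-\si'_j\eta(x'_j)}.
\]
The first factor cancels the factor $e^{-i\pi p\bar\eta}$ in (\ref{Tdef}) at $p=qg$.

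Now fix the combined configuration, with $n$ charges of signs
$\varsigma_1,\dots,\varsigma_n$ in order around the circle, and sum over $\eta$. At a
charge $\varsigma$ the function $\eta$ either jumps by $2\varsigma$, with weight $y$, or
does not jump, with weight $z\omega^{-\varsigma\eta}$. The sum is
$z^n\,{\rm tr}(L_{\varsigma_1}\cdots L_{\varsigma_n})$, where
\[
L_+=\begin{pmatrix}\omega^{-1}&0\\ \omega^{-1}-\omega&\omega\end{pmatrix},\qquad
L_-=\begin{pmatrix}\omega&\omega^{-1}-\omega\\0&\omega^{-1}\end{pmatrix}.
\]
Both matrices have determinant $1$, and both have the eigenvector $(1,1)$ with
eigenvalue $\omega^{-1}$. So the trace is $\omega^n+\omega^{-n}$ for every sequence of
signs. This proves (\ref{TZ}).

By Lemma \ref{jack}, equation (\ref{TZ}) says that
\[
T(p,y)\,A_p(z^2)-e^{i\pi p}A_p(\omega^2z^2)-e^{-i\pi p}A_p(\omega^{-2}z^2)
\]
vanishes at $p=0,g,2g,\dots$. Set $p=gx$. By (\ref{Abound}), each Taylor coefficient
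in $z$ of this expression is holomorphic for $\real x>0$, continuous for
$\real x\ge0$, and bounded there by a constant times $e^{\pi g|x|}$. Carlson's theorem
says that such a function, of exponential type less than $\pi$ and zero on the
nonnegative integers, vanishes identically. Lemma \ref{mellin} now gives (\ref{TQ}).
\QED

\appendix
\section{Appendix}

\subsection{Estimates on covariances}

\begin{lemma}\label{cov}
The kernel $C_t=-\pa_tG_t$ is positive semidefinite and satisfies (\ref{Cbound}). For
$x\ne0$,
\[
|G_\ep(x)|\le c_0\bigl(1+\log(\pi/|x|)\bigr),\qquad
\lim_{\ep\to0}G_\ep(x)=-2\log|1-e^{ix}|.
\]
\end{lemma}

\pr The function $\hat h(k)=-\chi'(|k|)$ is nonnegative, smooth and compactly
supported, and it vanishes near $0$. Let $h(x)=\int_{\bf R}\hat h(k)e^{ikx}dk$. This is
a Schwartz function with $h(0)=2$. By Poisson summation,
\[
C_t(x)=\sum_{k\in{\bf Z}}\hat h(tk)\,e^{ikx}
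=\frac1t\sum_{j\in{\bf Z}}h\Bigl(\frac{x+2\pi j}t\Bigr).
\]
The first form gives positivity and the second gives (\ref{Cbound}).

Since $G_\ep=\int_\ep^1C_t\,dt$, the bound on $G_\ep$ follows from (\ref{Cbound}). So does
local uniform convergence away from $0$. The limit is identified by its Fourier
coefficients.
\QED

\subsection{Estimates on solutions}

We use the Liouville--Green theorem in the following form
\cite[Chapter 6, Theorem 11.1]{Olv}.

\begin{lemma}\label{lg}
Let $b$ be a constant. Let $Q$ be analytic and nonzero near $[s_0,\infty)$, with
$\real\sqrt Q>0$ on that half line, and suppose that
\[
{\cal V}(s)=\int_s^\infty\bigl|Q^{-1/4}(Q^{-1/4})''-b\,Q^{-1/2}\bigr|\,du<\infty .
\]
Then $\psi''=(Q+b)\psi$ has a solution
$\psi=Q^{-1/4}\exp(-\int_{s_0}^s\sqrt Q)\,(1+\varepsilon(s))$ with
\[
|\varepsilon(s)|\le e^{{\cal V}(s)}-1,\qquad
|Q^{-1/2}\varepsilon'(s)|\le e^{{\cal V}(s)}-1 .
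\]
\end{lemma}

\re The function $\varepsilon$ is obtained by iterating a Volterra equation, and the
$n$th term is bounded by ${\cal V}^n/n!$. It is therefore holomorphic in any parameters
on which $Q$ and $b$ depend holomorphically, as long as the integrand of ${\cal V}$ has a
locally uniform integrable bound. In our applications that integrand is $O(e^{-s/2})$
or $O(e^{-gs/2})$.

\end{document}
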